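\documentclass[a4paper]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{subsection}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\HF}{\widehat{\mathit{HF}}}
\newcommand{\CF}{\widehat{\mathit{CF}}}
\newcommand{\HFK}{\widehat{\mathit{HFK}}}
\newcommand{\CFK}{\widehat{\mathit{CFK}}}
\newcommand{\CFD}{\widehat{\mathit{CFD}}}
\newcommand{\CFA}{\widehat{\mathit{CFA}}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\C}{\mathcal{C}}
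\newcommand{\D}{\mathcal{D}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\va}{\mathsf{a}}
\newcommand{\vb}{\mathsf{b}}
\newcommand{\vu}{\mathsf{u}}
\newcommand{\vv}{\mathsf{v}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Sym}{Sym}

\title[Local systems in bordered Floer homology]{Local systems in bordered Floer homology:\\ Periodic cube complexes in symmetric products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Hanselman, Rasmussen and Watson describe the bordered Floer homology of a three-manifold with torus boundary as a collection of immersed curves decorated with local systems, and leave open whether a non-trivial local system ever occurs. We show that every local system occurs as a direct summand, already for exteriors of hyperbolic knots in integer homology spheres. In particular, not every manifold with torus boundary is of loop type.

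The proof identifies a direct summand of a Floer complex in a symmetric product with the relative cellular chain complex of a periodic cube complex, whose homology can be any Alexander module.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section*{Introduction}

Let $\FF$ be the field with two elements and consider the ring $\Lambda=\FF[t,t^{-1}]$. A local system on an oriented circle is the same thing as a finite-dimensional $\Lambda$-module. For example, the push-forward of the constant local system $\FF$ along a connected $k$-fold cover is $\Lambda/(t^k-1)$. We call direct sums of such modules \emph{permutation modules}. If $k=2^am$ with $m$ odd, then the $(t-1)$-primary part of $\Lambda/(t^k-1)$ is $\Lambda/(t-1)^{2^a}$. Hence the local system $\Lambda/(t-1)^3$, whose monodromy is
\[
\begin{pmatrix}1&1&0\\0&1&1\\0&0&1\end{pmatrix},
\]
is not even a direct summand of a permutation module.

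This article relates three settings in which such modules appear.

\begin{enumerate}[label=(\Alph*)]
\item\label{A} \textbf{Fukaya categories of surfaces.} The indecomposable objects of the partially wrapped Fukaya category of a surface are immersed arcs and immersed closed curves with indecomposable local systems \cite{HKK17}. The local systems are the continuous parameters in this classification.

\item\label{B} \textbf{Bordered Floer homology.} Lipshitz, Ozsv\'ath and Thurston \cite{LOT18} associate to a three-manifold with boundary a module over a strands algebra, and Auroux \cite{Aur10} interprets it in the Fukaya category of a symmetric product of the punctured boundary. When $\partial M$ is a torus, Hanselman, Rasmussen and Watson \cite{HRW24,HRW22} show that this invariant amounts to a finite collection $\HF(M)$ of immersed closed curves with local systems. The manifold is of \emph{loop type} \cite{HW23} if curves without local systems suffice, where multiply covered curves are allowed.

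Whether every $M$ is of loop type is left open in these works, and we know of no counterexample in the later literature. Popovi\'c \cite{Pop23} exhibits non-trivial local systems in abstract complexes with the formal properties of knot Floer complexes, but does not realise them by manifolds.

\item\label{C} \textbf{Alexander modules.} If $X$ is an infinite cyclic cover of a finite complex, then $\widetilde H_*(X;\FF)$ is a finitely generated $\Lambda$-module. It is elementary that every finitely generated $\Lambda$-module is of the form $H_2(X;\FF)$.
\end{enumerate}

\subsection*{Our results}

We use the freedom in \ref{C} to show that all the parameters in \ref{A} are needed in \ref{B}. Let $M$ be the exterior of a knot in an integer homology sphere. We write $L(M)$ for the total local system which $\HF(M)$ carries on the simple closed curve parallel to the Seifert longitude (Definition~\ref{def:L}). If $M$ is of loop type, then $L(M)$ is a permutation module.

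\begin{theorem*}[Theorem~\ref{thm:main}]
Every finite-dimensional $\Lambda$-module is a direct summand of $L(M)$, where $M$ is the exterior of some hyperbolic knot in an integer homology sphere. In particular, there are manifolds with torus boundary which are not of loop type.
\end{theorem*}

We view Floer complexes as cellular chain complexes, as in the work of Dyckerhoff, Jasso and Lekili \cite{DJL21} on symmetric products of disks. Developing an observation from \cite{LOT15,LOT18}, they identify the Floer complex of two product Lagrangians with the cellular chain complex of an interval in the Bruhat order. The acyclicity of these intervals then computes the Floer homology. Here we choose an ordered set first and build the product Lagrangians from it. Our ordered set is a lattice of order ideals in an infinite poset with a free action of $\ZZ$. Its intervals are again acyclic, and the homology arises from the way in which certain convex subsets overlap. The action of $\ZZ$ is realised by a periodic domain and ends up as the monodromy of a local system.

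Once they are available on the longitude, local systems can be moved to other curves.

\begin{theorem*}[Theorem~\ref{thm:curves}]
Let $\gamma$ be a curve which occurs with the constant local system $\FF$ in the invariant of a knot exterior in an integer homology sphere. If $\gamma$ is not null-homologous in the boundary torus, then for every local system $L$ the pair $(\gamma,L)$ is a direct summand of the invariant of some knot exterior in an integer homology sphere.
\end{theorem*}

This applies, for example, to the distinguished curve of every knot in $S^3$.

Several other ingredients have precedents. Sarkar \cite{Sar12} relates grid homology to cell complexes. Our cuts are a form of the height functions of dimer theory \cite{Pro02}, and of the markings of a marked directed graph \cite{CHEP71}. Cube complexes of order ideals are standard, see \cite{AOS12}. Surfaces made of rectangles which touch at their corners are studied by Dynnikov and Prasolov \cite{DP17}. The passage from a diagram with boundary to a knot in Section~\ref{sec:closing} is a variant of constructions in \cite{Ni06,Juh08,BV18}.

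\subsection*{Future work}

Our construction only decorates curves which are homologically non-trivial. The invariant of a knot in $S^3$ has exactly one such curve, and its local system has rank one. Thus we do not decide whether non-trivial local systems occur for knots in $S^3$. That question concerns null-homologous curves, whose monodromy cannot be produced by a periodic domain.

\subsection*{Conventions}

Three-manifolds are compact, connected and oriented. Homology has coefficients in $\FF$ unless we indicate otherwise. A \emph{homology solid torus} is a three-manifold $M$ with torus boundary and $H_1(M;\ZZ)\cong\ZZ$; equivalently, it is the exterior of a knot in an integer homology sphere. For a $\Lambda$-module $G$ we write $\overline G$ for the module in which the actions of $t$ and $t^{-1}$ are exchanged. Several identifications below depend on a choice of orientation, and changing it replaces $G$ by $\overline G$. This does not affect our theorems, since we can always realise $G\oplus\overline G$.

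\section{Preliminaries}

We collect the results from Heegaard Floer theory which we use, and we express $L(M)$ in terms of a closed three-manifold.

\subsection{Floer complexes in symmetric products}

\subsubsection{Domains and twisted coefficients}

Let $(\Sigma,\boldsymbol\alpha,\boldsymbol\beta,w)$ be a pointed Heegaard diagram of genus $d$ for a closed three-manifold $Y$, see \cite{OS04a}. A \emph{generator} is an intersection point of the tori $\prod\alpha_i$ and $\prod\beta_i$ in $\Sym^d(\Sigma)$; we regard it as a $0$-chain on $\Sigma$. A \emph{region} is the closure of a component of the complement of the curves. A \emph{domain from $\x$ to $\y$} is an integral combination $D$ of regions such that
\[
\partial(\partial_\alpha D)=\y-\x,
\]
where $\partial_\alpha D$ is the part of $\partial D$ on the $\alpha$-curves. Only non-negative domains have holomorphic representatives. The \emph{periodic} domains are those with $\x=\y$ and $n_w(D)=0$. They form a group isomorphic to $H_2(Y;\ZZ)$.

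Suppose that $H_1(Y;\ZZ)\cong\ZZ$. Choose an additive integer-valued function $\omega$ on domains which vanishes on $\Sigma$ and maps the periodic domains isomorphically to $\ZZ$. Weighting each domain by $t^{\omega(D)}$ defines the complex $\CF(Y;\Lambda)$, see \cite[Section~8]{OS04b}. Two choices of $\omega$ which agree on periodic domains differ by a rescaling of the generators. For a $\Lambda$-module $W$ we write $\HF(Y;W)$ for the homology of $\CF(Y;\Lambda)\otimes_\Lambda W$. We denote the unique torsion $\mathrm{Spin}^c$ structure on $Y$ by $\mathfrak s_0$. A diagram is admissible for $\mathfrak s_0$ if its non-zero periodic domains have coefficients of both signs.

We need only one count of holomorphic disks, see \cite[Section~9]{Ras03}.

\begin{lemma}[Rasmussen]\label{lem:polygon}
Let $D$ be a domain from $\x$ to $\y$ which is an embedded disk with $2m$ convex corners, lying alternately in $\x$ and $\y$, and which contains no other point of $\x$. Suppose that $D$ does not factor through another generator as a sum of two non-zero non-negative domains. Then $D$ has Maslov index $1$, and the number of its holomorphic representatives up to translation is odd.
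\end{lemma}

For a split complex structure the representative corresponds to a real rational function with $m$ prescribed zeros and $m$ prescribed poles which interlace. The hypothesis on factorisations makes the count independent of the almost complex structure.

\subsubsection{Connected sums and surgery}

Let $J\subset Y$ be a null-homologous knot, described by a second base point $z$. Let $\C(J)$ be its knot Floer complex in the $\mathrm{Spin}^c$ structure $\mathfrak s_0$. This is a free complex over $\Lambda[U,V]$ in which a domain has weight $t^{\omega(D)}U^{n_w(D)}V^{n_z(D)}$. We write
\[
\CFK(J;\Lambda)=\C(J)/(U,V)
\]
and denote the homology of this quotient by $\HFK(J;\Lambda)$. For a knot $K\subset S^3$ we write $\C(K)$ for the usual complex over $\FF[U,V]$.

\begin{theorem}[Ozsv\'ath--Szab\'o]\label{thm:OS}
In this situation the following hold.
\begin{enumerate}
\item For $K\subset S^3$ there is a homotopy equivalence $\C(J\#K)\simeq\C(J)\otimes_{\FF[U,V]}\C(K)$ which preserves the Alexander grading.
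\item The complex of the figure-eight knot is homotopy equivalent to $\FF[U,V]\oplus\square$, where $\square$ is the Koszul complex of the sequence $(U,V)$.
\item Let $\widehat A_s$ be the part of $\C(J)/(UV)$ in Alexander grading $s$. The $\mathfrak s_0$-summand of $\HF(Y_{+1}(J);\Lambda)$ is the homology of the cone of a map
\[
\sum_s(v_s+h_s)\colon\bigoplus_{s\in\ZZ}\widehat A_s\longrightarrow\bigoplus_{s\in\ZZ}\CF(Y,\mathfrak s_0;\Lambda),
\]
where $v_s$ factors through the natural map $\widehat A_s\to\C(J)/(U,V-1)$ and $h_s$ factors through the natural map $\widehat A_s\to\C(J)/(U-1,V)$.
\end{enumerate}
\end{theorem}

For the first two statements see \cite[Theorem~7.1]{OS04c} and \cite{Ras03}. For the third see \cite[Theorem~1.1]{OS08}, together with the truncated version and the generalisations in Section~4 of that article.

\begin{remark}\label{rem:twisted}
These sources write the formulas with untwisted coefficients. We may take $\omega(D)$ to depend only on $\partial_\alpha D$, so that the twisting is a local system on the torus $\prod\alpha_i$, while the surgery changes only the $\beta$-curves. The identities between polygon counts in the proofs hold in each homotopy class separately, and the maps which have to be invertible are so by an area filtration. Moreover, $t$ has degree $0$ in $\mathfrak s_0$, so the grading arguments are unchanged. The proofs therefore give the statements above.
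\end{remark}

\subsection{Immersed curves}

Let $M$ be a homology solid torus. Let $\lambda\in H_1(\partial M;\ZZ)$ generate the kernel of the map to $H_1(M;\ZZ)$, and let $\ell$ be the simple closed curve of class $\lambda$ in the once-punctured torus $\partial M\setminus\{\mathrm{pt}\}$. A curve with a local system determines a type~D structure over the torus algebra. We write $\D_W$ for the one determined by $(\ell,W)$. In a suitable parametrisation of the boundary it has underlying vector space $W$ and structure map
\begin{equation}\label{eq:DW}
\delta(y)=\rho_{23}\otimes ty.
\end{equation}
We take all curves to be primitive, by pushing forward the local system of a multiply covered curve. With this convention, all local systems of a manifold of loop type are permutation modules. We use the following results from \cite[Sections~2--4]{HRW24}.

\begin{theorem}[Hanselman--Rasmussen--Watson]\label{thm:HRW}
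The type~D structure $\CFD(M)$ is homotopy equivalent to the direct sum of those determined by a unique finite collection $\HF(M)=\{(\gamma_j,L_j)\}$ of pairwise non-homotopic closed curves with local systems. For a local system $W$, the homology of $\CFA(M)\boxtimes\D_W$ is the direct sum of the intersection Floer homologies of the $(\gamma_j,L_j)$ with $(\ell,W)$. The $j$-th summand has dimension
\[
\begin{cases}
2\dim(L_j\otimes_\Lambda W)&\text{if }\gamma_j=\ell,\\
i(\gamma_j,\ell)\dim L_j\dim W&\text{otherwise},
\end{cases}
\]
where $\ell$ is suitably oriented and $i$ denotes the geometric intersection number.
\end{theorem}

\begin{definition}\label{def:L}
We let $L(M)=L_j$ if $\gamma_j=\ell$, and $L(M)=0$ if $\ell$ does not occur in $\HF(M)$.
\end{definition}

The next statement is a formal consequence of the pairing theorem and is presumably known to experts.

\begin{proposition}\label{prop:torsion}
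Let $Y$ be the Dehn filling of $M$ along $\lambda$. Then $L(M)$ is isomorphic to the torsion submodule of $\HF(Y;\Lambda)$.
\end{proposition}

\begin{proof}
The core of the filling torus generates $H_1(Y;\ZZ)$. Use the genus one bordered diagram of this solid torus, and let $\omega(D)$ be the multiplicity of $\partial D$ at a point of its $\beta$-circle. With coefficients in a finite-dimensional module $W$, the type~D structure of this diagram is \eqref{eq:DW}. The pairing theorem with twisted coefficients \cite[Chapter~9]{LOT18} thus identifies $\HF(Y;W)$ with the homology of $\CFA(M)\boxtimes\D_W$. By Theorem~\ref{thm:HRW} there is an integer $r$, independent of $W$, such that
\[
\dim\HF(Y;W)=r\dim W+2\dim(L(M)\otimes_\Lambda W).
\]
Write $\HF(Y;\Lambda)=\Lambda^{r'}\oplus G$ with $G$ a torsion module. Since $\Lambda$ is a principal ideal domain, the universal coefficient theorem gives
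\[
\dim\HF(Y;W)=r'\dim W+2\dim(G\otimes_\Lambda W).
\]
Taking $W=\Lambda/(f)$, where $f$ is irreducible and acts invertibly on $G$ and on $L(M)$, shows that $r=r'$. Taking $W=\Lambda/(f^k)$ for all irreducible $f$ and all $k$ then shows that $G$ and $L(M)$ have the same elementary divisors.
\end{proof}

\section{Floer complexes of periodic quivers}

In this section we associate a complex $C(\Gamma)$ of free $\Lambda$-modules to a quiver $\Gamma$ with some additional structure, and we prove two statements about it.
\begin{enumerate}
\item Theorem~\ref{thm:nerve} shows that the reduced homology of an infinite cyclic cover $X$ is the homology of $C(\Gamma_X)$ for an explicit quiver $\Gamma_X$.
\item Theorem~\ref{thm:summand} shows that $C(\Gamma_X)$ is a direct summand of a twisted knot Floer complex.
\end{enumerate}

\subsection{The complex $C(\Gamma)$}

\begin{definition}\label{def:quiver}
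A \emph{periodic quiver} is a quiver $\widetilde\Gamma$ with an automorphism $t$ which generates a free action of $\ZZ$ on the vertices and has finite quotient $\Gamma$, together with a sign $\eps_v=\pm1$ for every vertex $v\in\Gamma_0$. We require the two ends of each arrow to have opposite signs.

A \emph{circuit} is a directed cycle in $\Gamma$ without repeated vertices which lifts to a path from some vertex $\tilde v$ to $t\tilde v$. We call $\Gamma$ \emph{stitched} if it is the union of circuits $Z_1,\dots,Z_r$ with the following property. For each $i\geq2$, the intersection
\[
Z_i\cap(Z_1\cup\dots\cup Z_{i-1})
\]
is non-empty and has a perfect matching, that is, a set of arrows which contains each of its vertices exactly once as an endpoint.
\end{definition}

From now on $\Gamma$ is stitched. In particular it is strongly connected.

\begin{definition}
A \emph{cut} is a non-empty proper subset $I$ of the vertices of $\widetilde\Gamma$ which contains the source of every arrow whose target it contains.
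\end{definition}

Call a set of vertices a \emph{threshold} if it meets every orbit in a set of the form $\{t^n\tilde v: n\leq0\}$. Every cut is a threshold. Indeed, there is a path from each $\tilde v$ to $t\tilde v$, and by strong connectivity a cut can neither miss nor contain a whole orbit. The group $\ZZ^{\Gamma_0}$ acts freely and transitively on thresholds: $I+m$ is obtained from $I$ by moving its last element in the orbit $v$ forward by $m_v$ steps. In particular $tI=I+(1,\dots,1)$.

For a threshold $I$ and an arrow $a\colon v\to v'$ of $\Gamma$, let $x_I(a)$ be the number of lifts of $a$ which leave $I$ minus the number of those which enter $I$. Lifts of the two kinds cannot both exist, so $I$ is a cut if and only if $x_I\geq0$. Moreover,
\begin{equation}\label{eq:x}
x_{I+m}(a)=x_I(a)+m_v-m_{v'}\qquad\text{and}\qquad\sum_{a\in Z}x_I(a)=1
\end{equation}
for every circuit $Z$. The second identity holds because the preimage of $Z$ is a single bi-infinite path which begins inside $I$ and ends outside it. Hence $x_I$ takes values in $\{0,1\}$ when $I$ is a cut.

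\begin{lemma}\label{lem:convex}
Let $I$ and $I+m$ be cuts, and suppose that $\eps_vm_v\geq0$ for all $v$. Then $|m_v|\leq1$ for all $v$, and $I+m'$ is a cut whenever $0\leq\eps_vm'_v\leq\eps_vm_v$ for all $v$.
\end{lemma}

\begin{proof}
For an arrow $a\colon v\to v'$ we have $\eps_{v'}=-\eps_v$, and therefore
\[
x_{I+m'}(a)-x_I(a)=\eps_v\bigl(|m'_v|+|m'_{v'}|\bigr).
\]
Thus $x_{I+m'}(a)$ lies between $x_I(a)$ and $x_{I+m}(a)$, both of which belong to $\{0,1\}$. This proves the second claim, and the case $m'=m$ proves the first.
\end{proof}

\begin{definition}
Let $C(\Gamma)$ be the $\FF$-vector space whose basis is the set of cuts, with the $\Lambda$-action $I\mapsto tI$ and the differential
\[
\partial I=\sum_v\,(I+\eps_ve_v).
\]
Here $e_v\in\ZZ^{\Gamma_0}$ is the standard basis vector, and terms which are not cuts are omitted.
\end{definition}

In words, the differential adds a positive vertex to a cut or removes a negative one. By Lemma~\ref{lem:convex} every term of $\partial^2I$ occurs exactly twice, so that $\partial^2=0$.

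\subsection{The isomorphism $H(C(\Gamma_X))\cong\widetilde H_*(X)$}

\begin{definition}
A \emph{periodic flag complex} is a flag simplicial complex $X$ with an automorphism $t$ which has finitely many orbits of vertices, together with an integer-valued function $k$ on the vertices such that
\[
k(tu)=k(u)+3,\qquad\text{and}\qquad|k(u)-k(u')|\leq1\text{ for adjacent }u,u'.
\]
\end{definition}

\begin{theorem}\label{thm:nerve}
For every periodic flag complex $X$ there is a stitched periodic quiver $\Gamma_X$, with equally many positive and negative vertices, such that $H(C(\Gamma_X))\cong\widetilde H_*(X)$ as $\Lambda$-modules.
\end{theorem}

We first note that there are enough periodic flag complexes.

\begin{lemma}\label{lem:flag}
Every finitely generated $\Lambda$-module $G$ is isomorphic to $H_2(X)$ for some periodic flag complex $X$.
\end{lemma}

\begin{proof}
Choose a presentation of $G$ with $n$ generators and lift its matrix to $\ZZ[t^{\pm1}]$. The wedge of a circle and $n$ two-spheres has $\pi_2=\ZZ[t^{\pm1}]^n$. Attach one three-cell for each relation. The infinite cyclic cover of the resulting complex has $H_2\cong G$.

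Replace this complex by a homotopy equivalent finite simplicial complex. After one or more barycentric subdivisions it is flag, and its map to the circle is homotopic to a simplicial map to the boundary of a triangle. Let $X$ be the induced cover and let $k$ be the lifted map to the simplicial line. A cover of a flag complex is flag, which proves the lemma.
\end{proof}

\subsubsection{The quiver $\Gamma_X$}

We introduce symbols $T_j$ for $j\in\ZZ$, and $A_u$ and $B_u$ for every vertex $u$ of $X$. We call them \emph{events}, and we let $tT_j=T_{j+3}$, $tA_u=A_{tu}$ and $tB_u=B_{tu}$. Each event $E$ contributes to $\widetilde\Gamma_X$ a negative vertex $E^-$, a positive vertex $E^+$ and an \emph{internal} arrow $E^-\to E^+$. We write $E\Rightarrow E'$ for an arrow $E^+\to E'^-$. The remaining arrows are the following.
\begin{enumerate}[label=(\roman*)]
\item $T_j\Rightarrow T_{j+1}$ for all $j$.
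\item $T_{k(u)-1}\Rightarrow A_u\Rightarrow T_{k(u)+1}$ and $T_{k(u)-1}\Rightarrow B_u\Rightarrow T_{k(u)+1}$ for all $u$.
\item $A_u\Rightarrow B_{u'}$ whenever $u$ and $u'$ are distinct, are not adjacent, and $k(u')-k(u)\in\{0,1\}$.
\item $A_u^-\to B_u^+$ for all $u$.
\end{enumerate}
We write $\Gamma'_X$ for the quiver obtained by omitting the arrows (iv).

\begin{lemma}\label{lem:stitched}
The periodic quivers $\Gamma'_X$ and $\Gamma_X$ are stitched.
\end{lemma}

\begin{proof}
We list the circuits, one for each orbit of the data involved, and we write $k=k(u)$. The first circuit is $T_0\Rightarrow T_1\Rightarrow T_2\Rightarrow T_3$. Next come the circuits
\[
T_{k-1}\Rightarrow E\Rightarrow T_{k+1}\Rightarrow T_{k+2},\qquad E\in\{A_u,B_u\}.
\]
Then, for each arrow (iii), we take
\[
T_{k-1}\Rightarrow A_u\Rightarrow B_{u'}\Rightarrow T_{k(u')+1},
\]
followed by $T_{k+1}\Rightarrow T_{k+2}$ if $k(u')=k$. In each of these circuits, the vertices which have already appeared are perfectly matched by internal arrows. This exhausts $\Gamma_X'$. Finally, for each arrow (iv) we take
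\[
T_{k-1}^+\to A_u^-\to B_u^+\to T_{k+1}^-\to T_{k+1}^+\to T_{k+2}^-\to T_{k+2}^+.
\]
Its first, third and fifth arrows belong to $\Gamma_X'$ and form a perfect matching.
\end{proof}

\subsubsection{The cube complex}

Order the events by the transitive closure of $\Rightarrow$. A cut of $\widetilde\Gamma'_X$ contains, of each event $E$, either no vertex, or only $E^-$, or both vertices. We think of these three states as the cells $\{0\}$, $(0,1)$ and $\{1\}$ of an interval. A cut is then an order ideal of events in the state $\{1\}$, together with a set of minimal elements of its complement in the state $(0,1)$. Thus the cuts are the cells of a finite-dimensional cube complex $Q$, whose vertices form a distributive lattice of order ideals. By the definition of the differential, $C(\Gamma'_X)$ is the cellular chain complex $C_*(Q)$.

The next lemma plays the role of the acyclicity of Bruhat intervals in \cite{DJL21}.

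\begin{lemma}\label{lem:interval}
Let $I_0\subseteq I_1$ be vertices of $Q$. The subcomplex $Q[I_0,I_1]$ formed by the cuts $I$ with $I_0\subseteq I\subseteq I_1$ has the homology of a point.
\end{lemma}

\begin{proof}
We use induction on the finite number of events in $I_1\setminus I_0$. If there are none, the subcomplex is a point. Otherwise let $E$ be a maximal one, and let $I_1'=I_1\setminus\{E^-,E^+\}$. The cells of $Q[I_0,I_1]$ outside $Q[I_0,I_1']$ are those which contain $E^-$. The vertex $E^+$ has $E^-$ as its only immediate predecessor and has no successor in $I_1$. It can therefore be freely added to or removed from these cuts. Hence the relative chain complex is the cone of an isomorphism, and it is acyclic.
\end{proof}

\begin{notation}
For a finite set $\tau$ of vertices of $X$, let $Q_\tau$ consist of the cuts $I$ of $\widetilde\Gamma_X'$ such that $B_u^+\in I$ and $A_u^-\notin I$ for all $u\in\tau$. This is a subcomplex of $Q$, and $Q_\emptyset=Q$.
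\end{notation}

\begin{proposition}\label{prop:cover}
If $\tau$ is empty or is a simplex of $X$, then $Q_\tau$ has the homology of a point. Otherwise $Q_\tau$ is empty.
\end{proposition}

\begin{proof}
Consider a chain of events $A_u\Rightarrow\dots\Rightarrow B_{u'}$ which is not a single arrow (iii). It passes through some of the events $T_j$. The first of these has $j\geq k(u)+1$, the last has $j\leq k(u')-1$, and the indices increase along the chain. Hence such a chain exists if and only if $k(u')\geq k(u)+2$. Together with (iii), this shows that
\[
A_u<B_{u'}\text{ or }A_{u'}<B_u\quad\Longleftrightarrow\quad u\text{ and }u'\text{ are distinct and not adjacent}.
\]
If $A_u<B_{u'}$ for some $u,u'\in\tau$, then $Q_\tau$ is empty. If there is no such relation and $\tau\neq\emptyset$, then the order ideal generated by the events $B_u$, $u\in\tau$, is a vertex of $Q_\tau$. The ideal generated by $T_0$ is a vertex of $Q_\emptyset$. Since $X$ is flag, $Q_\tau$ is non-empty exactly in the stated cases.

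The vertices of $Q_\tau$ are closed under unions and intersections, and $Q_\tau$ contains every cut which lies between two of its vertices. So a non-empty $Q_\tau$ is a directed union of subcomplexes $Q[I_0,I_1]$, and Lemma~\ref{lem:interval} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nerve}]
By Lemma~\ref{lem:stitched} it remains to compute the homology. The cuts of $\widetilde\Gamma_X$ are the cuts of $\widetilde\Gamma'_X$ which lie in none of the $Q_{\{u\}}$. Thus $C(\Gamma_X)$ is the chain complex of the pair $(Q,\bigcup_uQ_{\{u\}})$, and it has the Mayer--Vietoris resolution
\[
\cdots\to\bigoplus_{|\tau|=2}C_*(Q_\tau)\to\bigoplus_{|\tau|=1}C_*(Q_\tau)\to C_*(Q)\to C(\Gamma_X)\to0.
\]
This is a bounded exact sequence of complexes of $\Lambda$-modules, because $tQ_\tau=Q_{t\tau}$. By Proposition~\ref{prop:cover}, the augmentations $C_*(Q_\tau)\to\FF$ define a $\Lambda$-linear quasi-isomorphism from the total complex of the resolution to the augmented simplicial chain complex of $X$.
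\end{proof}

\subsection{The Heegaard diagram of a stitched quiver}

We now turn the vertices of $\Gamma$ into polygons, and each circuit $Z_i$ into one $\alpha$-curve and one $\beta$-curve.

\subsubsection{The polygons}

Let $\mathcal P$ be the disjoint union of the sets of arrows of $Z_1,\dots,Z_r$. We call its elements \emph{sites}. Each site is labelled by an arrow of $\Gamma$, and every arrow occurs as a label. Suppose that $\sigma_\alpha$ and $\sigma_\beta$ are permutations of $\mathcal P$, each of which has $r$ cycles, along which the labels read $Z_1,\dots,Z_r$.

For $v\in\Gamma_0$ we define a graph $O_v$. Its vertices are the sites whose label is incident to $v$. For each site $p$ whose label ends at $v$, it has an $\alpha$-edge from $p$ to $\sigma_\alpha(p)$ and a $\beta$-edge from $p$ to $\sigma_\beta(p)$. Every vertex of $O_v$ lies on one edge of each colour, so $O_v$ is a disjoint union of circles.

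\begin{lemma}\label{lem:circles}
The permutations can be chosen so that every $O_v$ is a single circle.
\end{lemma}

\begin{proof}
We add the circuits one at a time. On the sites of a new circuit $Z_i$ we first let both permutations be the cyclic one. This adds a circle with two edges to $O_v$ for each vertex $v$ of $Z_i$. If $v$ has not appeared before, nothing more is needed.

The other vertices of $Z_i$ are perfectly matched as in Definition~\ref{def:quiver}. Let $a\colon v\to v'$ belong to the matching, let $p$ be the new site with label $a$, and let $p'$ be an old site with the same label. Conjugate $\sigma_\beta$ by the transposition of $p$ and $p'$. This preserves the sequences of labels along its cycles. In $O_v$ it exchanges the ends at $p$ and $p'$ of two $\beta$-edges which lie on different circles, and so it joins these circles into one. The same happens in $O_{v'}$, and no other graph changes. Doing this for every arrow of the matching completes the inductive step.
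\end{proof}

Fix such permutations, and let $R_v$ be a polygon with boundary $O_v$. Orient $R_v$ so that its boundary runs along the $\alpha$-edges from $p$ to $\sigma_\alpha(p)$ if $\eps_v=1$, and in the opposite direction if $\eps_v=-1$. A site $p$ with label $v\to v'$ is a corner of exactly two polygons, $R_v$ and $R_{v'}$. Its coefficient is $\eps_v$ in both $\partial(\partial_\alpha R_v)$ and $\partial(\partial_\alpha R_{v'})$.

Take a small oriented disk in which an $\alpha$-arc crosses a $\beta$-arc. Because the two coefficients agree, the two corners at $p$ can be glued into opposite quadrants of this disk, respecting colours and orientations. Do this at every site and thicken the rest of each side. The result is a compact connected oriented surface $N$, which is a regular neighbourhood of the union of the polygons. The sides join up to form disjoint simple closed curves $\alpha_1,\dots,\alpha_r$ and disjoint simple closed curves $\beta_1,\dots,\beta_r$. These correspond to the cycles of $\sigma_\alpha$ and $\sigma_\beta$, and they cross exactly at the sites. Every region of $N$ other than the polygons meets $\partial N$.

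\subsubsection{Generators and domains}

\begin{notation}
For a threshold $I$ and for $m\in\ZZ^{\Gamma_0}$ we let
\[
\x_I=\sum_{p\in\mathcal P}x_I(\text{label of }p)\,p,\qquad D_m=\sum_v\eps_vm_vR_v,\qquad P=\sum_v\eps_vR_v.
\]
\end{notation}

\begin{proposition}\label{prop:diagram}
The diagram $(N,\boldsymbol\alpha,\boldsymbol\beta)$ has the following properties.
\begin{enumerate}
\item We have $\partial(\partial_\alpha D_m)=\x_{I+m}-\x_I$. In particular, $\x_I=\x_{I'}$ if and only if $I'=t^nI$ for some $n$.
\item The $0$-chain $\x_I$ consists of one point on each curve if $I$ is a cut, and it has a negative coefficient otherwise.
\item The curves can be oriented so that $\partial P=\sum\alpha_i-\sum\beta_i$. Over any field, every linear relation between the homology classes of the curves in $N$ is a multiple of this one.
\end{enumerate}
\end{proposition}

\begin{proof}
A site with label $v\to v'$ has coefficient $m_v-m_{v'}$ in $\partial(\partial_\alpha D_m)$. The first two statements now follow from \eqref{eq:x} and the connectedness of $\Gamma$. For the third, orient the curves along $\sigma_\alpha$ and $\sigma_\beta$. A relation between their classes is the boundary of a $2$-chain, which must vanish on the regions that meet $\partial N$. This chain is therefore of the form $D_m$, with coefficients in the given field, and it satisfies $\partial(\partial_\alpha D_m)=0$. Hence $m$ is constant.
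\end{proof}

\subsection{The summand $C(\Gamma)\subseteq\CFK(J;\Lambda)$}\label{sec:closing}

\begin{theorem}\label{thm:summand}
Let $\Gamma$ be a stitched periodic quiver with equally many positive and negative vertices. There are a closed three-manifold $Y$ with $H_1(Y;\ZZ)\cong\ZZ$ and a null-homologous knot $J\subset Y$ such that, for a suitable Heegaard diagram, $C(\Gamma)$ is a direct summand of $\CFK(J;\Lambda)$.
\end{theorem}

We complete $N$ to a closed Heegaard diagram by gluing on a Seifert surface for $J$. The following lemma selects the gluing.

\subsubsection{The choice of gluing}

Let $\Sigma_1$ be a surface with connected boundary which is obtained by attaching one-handles to $\partial N$. Let $H=H_1(\Sigma_1;\ZZ)$, with its unimodular intersection form. Let $\sA$ and $\sB$ be the subgroups spanned by the $\alpha$-curves and by the $\beta$-curves.

\begin{lemma}\label{lem:gluing}
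For a suitable $\Sigma_1$ there is an isometry $\phi\colon\sA^\perp/\sA\to\sB^\perp/\sB$ such that the quotient of $H/(\sA+\sB)$ by the relations $y=\phi(y)$ is infinite cyclic.
\end{lemma}

\begin{proof}
Let $\mathsf s=\sum\alpha_i=\sum\beta_i\in H$. By Proposition~\ref{prop:diagram}(3), the classes $\mathsf s,\alpha_2,\dots,\alpha_r,\beta_2,\dots,\beta_r$ are linearly independent modulo every prime, so they are part of a basis of $H$. Using the Smith normal form, choose bases $(\va_i)$ of $\langle\alpha_2,\dots,\alpha_r\rangle$ and $(\vb_i)$ of $\langle\beta_2,\dots,\beta_r\rangle$ such that $\va_i\cdot\vb_j=d_i\delta_{ij}$ for some integers $d_i$. By unimodularity there are $\vu_i\in\sA^\perp$ and $\vv_i\in\sB^\perp$ with
\[
\vu_i\cdot\vb_j=\va_j\cdot\vv_i=\delta_{ij}.
\]
Every alternating integer matrix is the Gram matrix of some vectors in a sum of hyperbolic planes. After attaching more handles and adding such vectors, we may therefore assume that all products among the $\vu_i$ and $\vv_j$ vanish.

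The quadruples $(\va_i,\vb_i,\vu_i,\vv_i)$ now span mutually orthogonal unimodular sublattices. Their orthogonal complement contains the primitive vector $\mathsf s$, so it is an orthogonal sum $\langle\mathsf s,\mathsf s^*\rangle\oplus H'$ with $\mathsf s\cdot\mathsf s^*=1$. We obtain
\[
\sA^\perp/\sA=H'\oplus\bigoplus_i\langle\vu_i,\ \vb_i-d_i\vv_i\rangle,\qquad
\sB^\perp/\sB=H'\oplus\bigoplus_i\langle\va_i-d_i\vu_i,\ \vv_i\rangle,
\]
where each displayed pair has product $1$. On $H'$ let $\phi$ be a sum of blocks $\left(\begin{smallmatrix}1&-1\\1&0\end{smallmatrix}\right)$ in a symplectic basis, so that $1-\phi$ is invertible there. On the other summands let
\[
\phi(\vu_i)=\vv_i,\qquad\phi(\vb_i-d_i\vv_i)=-(\va_i-d_i\vu_i)+(1-2d_i)\vv_i.
\]
This is an isometry. Modulo $\sA+\sB$ the relations read
\[
H'=0,\qquad\vu_i=\vv_i,\qquad-d_i\vv_i=d_i\vu_i+(1-2d_i)\vv_i.
\]
The last two are equivalent to $\vu_i=\vv_i=0$. The quotient is thus freely generated by $\mathsf s^*$.
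\end{proof}

\subsubsection{The closed diagram}

Let $\Sigma_\alpha$ and $\Sigma_\beta$ be obtained by compressing $\Sigma_1$ along the $\alpha$-curves and along the $\beta$-curves. They are connected surfaces of the same genus $g$, with first homology groups $\sA^\perp/\sA$ and $\sB^\perp/\sB$.

Let $S$ be a surface of genus $g$ with connected boundary, presented as a disk with $2g$ bands. Let $\xi_1,\dots,\xi_{2g}$ be the cocores of the bands. Extend the cores through the disk to disjoint arcs $\eta_1,\dots,\eta_{2g}$, all of whose ends lie in a short interval of $\partial S$ away from the bands. Let $w$ and $z$ be the endpoints of this interval. Each of the two families of arcs cuts $S$ into a disk. Moreover, $\xi_i$ meets $\eta_j$ only if $i=j$, and then in a single point $c_i$.

Let $\Sigma=\Sigma_1\cup_\partial S$. Choose diffeomorphisms $f_\alpha\colon S\to\Sigma_\alpha$ and $f_\beta\colon S\to\Sigma_\beta$ which are the identity on the boundary and such that $f_\beta f_\alpha^{-1}$ induces $\phi$. This is possible because the mapping class group surjects onto the integral symplectic group. After an isotopy the images of the arcs avoid the compressing disks, and we add the closed curves
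\[
\alpha_i'=\xi_i\cup f_\alpha(\xi_i),\qquad\beta_i'=\eta_i\cup f_\beta(\eta_i),\qquad 1\leq i\leq2g.
\]
Each colour now has $r+2g$ curves with connected complement, and $r+2g$ is the genus of $\Sigma$. So this is a Heegaard diagram of a closed three-manifold $Y$. Its first homology is the group in Lemma~\ref{lem:gluing}, which is $\ZZ$. One of the two arcs of $\partial S$ between $w$ and $z$ avoids the $\alpha$-curves, and the other avoids the $\beta$-curves. The base points therefore describe the null-homologous knot $J=\partial S$.

We make one last isotopy. The complement in $\Sigma_1$ of all $\alpha$-curves, old and new, is connected. From each side of each arc $f_\alpha(\xi_i)$ we push a finger through this complement to a small neighbourhood of $w$. Afterwards
\begin{equation}\label{eq:finger}
\text{the region containing $w$ borders each curve $\alpha_i'$ from both sides.}
\end{equation}
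For a cut $I$, the $0$-chain $\widehat\x_I=\x_I+c_1+\dots+c_{2g}$ is a generator of this diagram.

\begin{lemma}\label{lem:isolated}
Let $D\geq0$ be a domain with $n_w(D)=n_z(D)=0$ between two generators, one of which is $\widehat\x_I$. Then $D$ is a combination of the polygons $R_v$, and the other generator is $\widehat\x_{I'}$ for a cut $I'$.
\end{lemma}

\begin{proof}
The $1$-chain $\partial_\alpha D$ crosses $\partial S$ only in the arc between $w$ and $z$ which avoids the $\beta$-curves. Its algebraic intersection number with that arc is $\pm(n_w(D)-n_z(D))=0$. Hence the two generators have equally many points in $S$, and both contain every $c_i$. It follows that $\partial D$ has constant multiplicity along each $\alpha_i'$ and each $\beta_i'$.

By \eqref{eq:finger} and the non-negativity of $D$, the multiplicity along $\alpha'_i$ is both non-negative and non-positive, so it is zero. As the complement of the arcs $\eta_j$ in $S$ is connected and contains $w$, the domain $D$ vanishes on $S$. Consequently the multiplicity along each $\beta_i'$ is zero as well. Thus $D$ is a combination of the regions cut out of $\Sigma_1$ by the original curves, and it vanishes near $\partial\Sigma_1$. This means that $D=D_m$ for some $m$. The last claim follows from parts (1) and (2) of Proposition~\ref{prop:diagram}.
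\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:summand}]
The domain $P$ is periodic and primitive, so it generates the periodic domains of the closed diagram. It has coefficients of both signs, so the diagram is admissible. Choose $\omega$ with $\omega(P)=1$.

The first Chern class of the $\mathrm{Spin}^c$ structure of $\widehat\x_I$ evaluates on $P$ to the Euler measure of $P$ plus $2n_{\widehat\x_I}(P)$, see \cite{OS04b,Lip06}. Each site is a corner of one positive and one negative polygon, so all contributions from corners cancel. What remains is $\sum_v\eps_v=0$. Thus the generators $\widehat\x_I$ belong to $\mathfrak s_0$.

By Lemma~\ref{lem:isolated} these generators span a direct summand of $\CFK(J;\Lambda)$. The domains which can contribute to its differential are the $D_m\geq0$ for which $I$ and $I+m$ are cuts. If $D_m=R_v$, then the corners of $R_v$ lie alternately in $\widehat\x_I$ and $\widehat\x_{I+m}$, and $R_v$ contains no other point of $\widehat\x_I$. It has no non-trivial factorisation, again by Lemma~\ref{lem:isolated}. So Lemma~\ref{lem:polygon} shows that it has index $1$ and contributes to the differential. In general, Lemma~\ref{lem:convex} factors $D_m$ into $\sum_v|m_v|$ polygons of this kind. Its index is therefore $\sum_v|m_v|$, and only the single polygons contribute.

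Finally, fix a cut $I_0$. By Proposition~\ref{prop:diagram}(1) and the preceding paragraph, the assignment
\[
I_0+m\longmapsto t^{\omega(D_m)}\,\widehat\x_{I_0+m}
\]
is an isomorphism of complexes of $\Lambda$-modules from $C(\Gamma)$ to this summand.
\end{proof}

\subsection{Examples}

\subsubsection{A single circuit}

If $X$ is empty, then $\Gamma_X$ is a single circuit of length six. The surface $N$ is an annulus in which two parallel curves bound a necklace of six bigons. The complex $Q$ is a line, and $H(C(\Gamma_X))=\Lambda/(t-1)$. This is the familiar twisted Floer homology of $S^1\times S^2$.

\subsubsection{A Jordan block of size three}

Let $X$ have vertex set $\ZZ\times\ZZ/n$, with edges from $(j,i)$ to $(j+1,i)$. Let $t(j,i)=(j+3,i+1)$ and $k(j,i)=j$. Thus $X$ consists of $n$ lines which are permuted cyclically, and
\[
H(C(\Gamma_X))\cong\widetilde H_0(X)\cong\Lambda/(1+t+\dots+t^{n-1}).
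\]
For $n=4$ this is the module $\Lambda/(t-1)^3$ from the introduction. In this case there are $27$ orbits of events, and the proof of Lemma~\ref{lem:stitched} uses $1+24+72+12=109$ circuits. The surface $N$ therefore carries $54$ polygons and $109$ curves of each colour.

\section{Local systems of manifolds with torus boundary}

It remains to move the summand from a knot to a closed manifold, and from there to a manifold with torus boundary.

\subsection{Twisted Floer homology of closed manifolds}

\begin{theorem}\label{thm:closed}
Every finitely generated $\Lambda$-module $G$ is a direct summand of $\HF(Y';\Lambda)$ for some closed three-manifold $Y'$ with $H_1(Y';\ZZ)\cong\ZZ$.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:flag} and Theorems~\ref{thm:nerve} and~\ref{thm:summand}, the module $G$ is a direct summand of $\HFK(J;\Lambda)$ for a null-homologous knot $J$ in a manifold $Y$ with $H_1(Y;\ZZ)\cong\ZZ$. Let $Y'$ be obtained by $(+1)$-surgery on the connected sum $J'$ of $J$ with the figure-eight knot. Then $H_1(Y';\ZZ)\cong\ZZ$. By parts (1) and (2) of Theorem~\ref{thm:OS},
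\[
\C(J')\simeq\C(J)\oplus\C'',\qquad\text{where }\C''=\C(J)\otimes_{\FF[U,V]}\square.
\]
The complex $\square$ becomes contractible when $U$ or $V$ is set equal to $1$. Hence the maps $v_s$ and $h_s$ in Theorem~\ref{thm:OS}(3) are null-homotopic on the part of $\widehat A_s$ which comes from $\C''$. It follows that $\C''/(UV)$ is a direct summand of the mapping cone, up to homotopy equivalence and a shift.

Since $\C''$ is free, $\C''/(UV)$ is quasi-isomorphic to the cone of multiplication by $UV$ on $\C''$. The Koszul complex resolves $\FF$, so there is a $\Lambda[U,V]$-linear quasi-isomorphism $\C''\to\CFK(J;\Lambda)$, and $UV$ acts by zero on its target. The homology of $\C''/(UV)$ is therefore $\HFK(J;\Lambda)^{\oplus2}$, which has $G$ as a direct summand.
\end{proof}

\subsection{Local systems on the longitude}

\begin{theorem}\label{thm:main}
For every finite-dimensional $\Lambda$-module $L$ there is a hyperbolic knot in an integer homology sphere whose exterior $M$ has $L$ as a direct summand of $L(M)$. For $L=\Lambda/(t-1)^3$, the manifold $M$ is not of loop type.
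\end{theorem}

\begin{proof}
Let $Y'$ be the manifold given by Theorem~\ref{thm:closed} for $G=L$. Every knot in a closed orientable three-manifold is homotopic to a hyperbolic knot, by a theorem of Myers \cite{Mye93}. So we may choose a hyperbolic knot $c\subset Y'$ which generates $H_1(Y';\ZZ)$. Let $M$ be its exterior.

Some closed surface in $Y'$ meets $c$ algebraically once, so the meridian of $c$ is null-homologous in $M$. Thus $M$ is a homology solid torus, the meridian of $c$ is $\lambda$, and $Y'$ is the filling of $M$ along $\lambda$. Filling $M$ along a longitude of $c$ gives an integer homology sphere. By Proposition~\ref{prop:torsion}, $L$ is a direct summand of $L(M)$. The last statement holds because $\Lambda/(t-1)^3$ is not a direct summand of a permutation module.
\end{proof}

\subsection{Local systems on other curves}

\begin{theorem}\label{thm:curves}
Let $M$ be a homology solid torus such that $(\gamma,\FF)$ is a direct summand of $\HF(M)$, where $[\gamma]\neq0$ in $H_1(\partial M;\ZZ)$. For every local system $L$ there is a homology solid torus $M'$ with the same boundary such that $(\gamma,L)$ is a direct summand of $\HF(M')$.
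\end{theorem}

\begin{proof}
Choose a simple closed curve $\mu\subset\partial M$ with $n=\gamma\cdot\mu>0$. Let $W$ be the $\Lambda$-module induced from $L\oplus\overline L$, regarded as a module over $\FF[t^{\pm n}]$ on which $t^n$ acts by the monodromy. Then $W\cong\overline W$, and both of the local systems $(W,t^n)$ and $(W,t^{-n})$ have $L$ as a direct summand. By Theorems~\ref{thm:main} and~\ref{thm:HRW} there is a homology solid torus $M_W$ such that $\D_W$ is a direct summand of $\CFD(M_W)$, up to homotopy equivalence.

Push $\mu$ into the interior of $M$ to obtain a knot $c$. Let $M'$ be the result of replacing a tubular neighbourhood of $c$ by $M_W$, with the longitude of $M_W$ glued to the meridian of $c$. This does not change the homology. Let $\mathcal B$ be the type~DA bimodule of the exterior of $c$ in $M$. The pairing theorem for bimodules \cite{LOT15} gives
\[
\CFD(M')\simeq\mathcal B\boxtimes\CFD(M_W),
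\]
so $\mathcal B\boxtimes\D_W$ is a direct summand of $\CFD(M')$, up to homotopy equivalence.

As in the proof of Proposition~\ref{prop:torsion}, $\D_W$ is the twisted type~D structure of the tubular neighbourhood of $c$. The pairing theorem respects the homology classes of domains. Hence $\mathcal B\boxtimes\D_W$ is homotopy equivalent to $\CFD(M)$ with coefficients in $W$, where a periodic class $B\in H_2(M,\partial M;\ZZ)$ has weight $t^{B\cdot c}$. Now $B\cdot c=\pm\,\partial B\cdot\mu$, and this is a linear function of the multiplicities of $B$ at the boundary of the Heegaard surface. After rescaling the generators, we may therefore assume that the exponent of $t$ in each term of the structure map depends only on its algebra element, through a grading of the torus algebra.

Twisting by such a grading is an additive functor which preserves homotopy equivalences. We may thus apply it to the decomposition in Theorem~\ref{thm:HRW}. The exponents add up to $\pm\,\gamma\cdot\mu$ along $\gamma$, so the summand $(\gamma,\FF)$ becomes $\gamma$ with the local system $(W,t^{\pm n})$. This has $(\gamma,L)$ as a direct summand.
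\end{proof}

\end{document}
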